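\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Hs}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}

\title{The free energy of a Coulomb gas on a Jordan curve\\ in an arbitrary analytic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the free energy of a Coulomb gas on an analytic Jordan curve up to $o(1)$, for every real-analytic potential and every $\beta>0$. Nothing is assumed about the equilibrium measure. Its support may have several components, its density may vanish in the bulk or to high order at an edge, and the effective potential may vanish off the support. The result includes $\beta$-ensembles on the real line. Each zero of the density contributes an explicit multiple of $\log n$. The remaining terms are a Grunsky determinant, a renormalized Dirichlet energy, a theta series, and constants that depend only on $\beta$ and the orders of vanishing. The proof transports every singularity down to the microscopic scale, where it becomes a local perturbation of the circular $\beta$-ensemble.
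\end{abstract}

\section{Introduction}

Fix a $C^\infty$ Jordan curve $\gamma$, a continuous potential $V:\gamma\to\R$ and $\beta>0$. The Coulomb gas is the probability measure on $\gamma^n$ whose normalizing constant is the partition function
\begin{equation}\label{Zn}
Z_n=\frac1{n!}\int_{\gamma^n}\prod_{k<l}|z_k-z_l|^\beta\prod_{k=1}^ne^{-\frac\beta2nV(z_k)}|dz_k| .
\end{equation}
For signed measures we write
\[
U^\rho(z)=\int\log\frac1{|z-z'|}\,d\rho(z'),\qquad \En(\rho,\rho')=\iint_{z\ne z'}\log\frac1{|z-z'|}\,d\rho(z)d\rho'(z'),
\]
as well as $\En(\rho)=\En(\rho,\rho)$ and $\rho(f)=\int f\,d\rho$. The equilibrium measure $\mu$ minimizes $\En(\mu)+\mu(V)$ among probability measures on $\gamma$. We denote the minimum by $I$, the support by $S$ and the arc-length density by $w$. The effective potential $V_{\rm eff}=U^\mu+V/2-\text{const}$ is nonnegative on $\gamma$ and zero on $S$, see \cite{ST}. Our only hypothesis is the following.

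\begin{assum}\label{ass}
The curve $\gamma$ and the potential $V$ are real-analytic near $\{V_{\rm eff}=0\}$.
\end{assum}

Our aim is to expand $\log Z_n$ up to $o(1)$. The logarithmic and constant terms are the ones that are expected to reflect conformal field theory \cite{WZ}. For $V=0$, the expansion was proven in \cite{J22} at $\beta=2$ and in \cite{CJ} at every $\beta$, and arcs were treated in \cite{CJV}. Our starting point is the work of Johansson and Wolfs \cite{JW}, who allow a potential provided that $w>0$ on all of $\gamma$. They pull the gas back to the unit circle $\T$ by a parametrization that preserves equilibrium measures. When the potential gets stronger, zeros of $w$ and then gaps appear, and this parametrization degenerates.
\medbreak

The same obstacle is present on the real line. A potential is called \emph{regular} if $w$ is positive inside $S$ and vanishes like a square root at the endpoints, and $V_{\rm eff}>0$ off $S$. For regular potentials the expansion is known at every $\beta$ \cite{BG1,BG2,Sh,BGK}, with explicit constant terms at $\beta=2$ in \cite{CGM,CFWW}. The other potentials are called \emph{singular}, and they are the phase transitions of the model. At $\beta=2$, particular singularities have been analyzed by Riemann--Hilbert methods, among them the closing of a gap \cite{BDJ,BI} and the birth of a cut \cite{BL,Cl} predicted in \cite{Ey}. At general $\beta$, the best published expansion for singular densities that we know of has an error $o(n)$ \cite{LS}, see \cite[\S2]{BLS}. In \cite{BLS}, a central limit theorem is proven for test functions that satisfy linear constraints at the singular points. In \cite{FGSW}, a zero of $V_{\rm eff}$ off $S$ is shown to cause a transition at $\beta=1$.

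We obtain the expansion up to $o(1)$ for all these cases at once, with any number of singularities of any order.

\section{Main results}

Under Assumption \ref{ass}, either $S=\gamma$, or $S$ is a finite union of disjoint arcs. Its components are denoted by $S_1,\dots,S_q$. There are finitely many \emph{special points} $a$, and each has an exponent $p_a$ and a coefficient $b_a>0$ (see Proposition \ref{normal}):
\[
\begin{array}{lll}
\text{interior zeros:}& w(z)\sim b_a|z-a|^{p_a-1},& p_a\in\{3,5,\dots\},\\
\text{endpoints of }S:& w(z)\sim b_a|z-a|^{p_a-1},& p_a\in\{\frac32,\frac72,\dots\},\\
\text{outposts }a\notin S:& V_{\rm eff}(z)\sim b_a|z-a|^{p_a},& p_a\in\{2,4,\dots\}.
\end{array}
\]
The microscopic scale at $a$ is $r_a=(nb_a)^{-1/p_a}$. We put
\[
\vt=1-\frac\beta2,\qquad c_\beta=\frac{(\pi\beta)^{\beta/2}e^{\vt}}{\Gamma(1+\frac\beta2)},\qquad
\kappa_a=\frac{\vt^2}{2\beta}\,\frac{(p_a-1)^2}{p_a}-\frac{\mathbf 1_{\{a\text{ is an endpoint}\}}}{16p_a}\quad(a\in S).
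\]
Three further objects enter the expansion.
\medbreak

\emph{The Dirichlet energy.} Given $\varphi:S\to\R$, let $u$ be the bounded harmonic function on $\widehat\C\setminus S$ that equals $\varphi$ plus a constant on each $S_j$ and has zero flux out of each $S_j$. Set $\D_S(\varphi)=\frac1{4\pi}\int|\nabla u|^2$. Equivalently,
\begin{equation}\label{var}
\frac1\beta\D_S(\varphi)=\max_{\rho\in\Hs(S)}\Big(\rho(\varphi)-\frac\beta2\En(\rho)\Big),
\end{equation}
where $\Hs(S)$ is the Hilbert space of finite-energy distributions on $S$ with zero mass on each component. For $\varphi=g-\vt\log w$ with $g$ smooth, we require instead that $u-q_a\log|z-a|$ be bounded near each special point $a\in S$, where $q_a=-\vt(p_a-1)$. We then take the finite part
\[
\D^{\rm fp}_S(\varphi)=\lim_{\delta\to0}\Big(\frac1{4\pi}\int_{\{|z-a|>\delta\ \forall a\}}|\nabla u|^2-\frac12\sum_{a\in S}q_a^2\log\frac1\delta\Big).
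\]

\emph{The Grunsky determinant.} Choose smooth, positively oriented parametrizations $T_j:S_j^\circ\to S_j$. Here $S_j^\circ$ is an arc of $\T$ with endpoints $e_j,e_j'$, or all of $\T$ if $S=\gamma$. Define $K$ on $\bigoplus_j\Hs(S_j^\circ)$ by $\En(T_*\rho)=\langle\rho,(I+K)\rho\rangle$. This operator has a smooth kernel, so it is trace class, and $I+K>0$. Set
\[
\mathcal A(S)=-\frac12\log\det(I+K)-\frac1{16}\sum_{\rm arcs}\log\big(|T_j'(e_j)T_j'(e_j')|\,|e_j-e_j'|^2\big).
\]
By Proposition \ref{indep}, this depends only on the set $S$.
\medbreak

\emph{The theta series.} Take integers $n_j$, one for each component, and integers $0\le m_a\le\sqrt n$, one for each outpost, with total sum $n$. Let $\omega$ be the signed measure that has mass $n_j-n\mu(S_j)$ on $S_j$ and an atom $m_a$ at each outpost, and whose potential is constant on each $S_j$. Summing over all such integers, set
\begin{gather*}
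\Theta_n(g)=\sum\exp\Big(-\frac\beta2\En(\omega)+\omega(g)-\vt\int_S\log w\,d\omega\Big)\prod_{a\notin S}\mathcal M_a(m_a),\\
\mathcal M_a(m)=\Big(\frac{(en)^\vt}{c_\beta}\Big)^m\,\frac{r_a^{m+\beta m(m-1)/2}}{m!}\int_{\R^m}\prod_{i<k}|t_i-t_k|^\beta\prod_ie^{-\beta t_i^{p_a}}dt_i .
\end{gather*}
If $S$ is connected and there are no outposts, then $\Theta_n=1$.

\begin{thm}\label{main}
For every $\beta>0$ there are real constants $C_\beta(p)$ and $C_\beta(p,p')$ with the following property. If $\gamma$ and $V$ satisfy Assumption \ref{ass} and $g\in C^\infty(\gamma)$ is real, then, as $n\to\infty$,
\begin{align*}
\log Z_n+\log\E\big[e^{\sum_kg(z_k)-n\mu(g)}\big]={}&-\frac\beta2n^2I-\vt n\log n+n\Big(\log c_\beta-\vt\int\log w\,d\mu\Big)\\
&+\sum_{a\in S}\kappa_a\log(nb_a)+\log\Theta_n(g)\\
&+\mathcal A(S)+\frac1\beta\D_S^{\rm fp}(g-\vt\log w)+C+o(1).
\end{align*}
The constant $C$ is the sum of $C_\beta(p_a)$ over the interior zeros and of $C_\beta(p,p')$ over the arcs of $S$, where $p,p'$ are the exponents at the two ends of the arc. If $S=\gamma$, the sum over arcs is replaced by $\frac12\log\frac\beta2$.
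\end{thm}

The case $g=0$ is the expansion of the free energy. Subtracting it from the general case gives the fluctuations.

\begin{thm}\label{clt}
Under the same assumptions,
\[
\log\E\big[e^{\sum_kg(z_k)-n\mu(g)}\big]=\Big(1-\frac2\beta\Big)\D_S(g,\log w)+\frac1\beta\D_S(g)+\log\frac{\Theta_n(g)}{\Theta_n(0)}+o(1).
\]
\end{thm}

Theorem \ref{main} also gives the free energy on $\R$ for every real-analytic $V$ with $V(x)/\log|x|\to\infty$. Indeed, restricting the particles to a large interval changes $Z_n$ by a factor $1+o(1)$ \cite{BG1}. The interval can then be closed up to a smooth Jordan curve, with $V$ so large on the added part that $V_{\rm eff}>0$ there.
\medbreak

We compare with earlier results. For $S=\gamma$ and $w>0$, we recover the analytic case of \cite[Thm. 2.1 \& 2.3]{JW}. Choosing for $T$ the exterior conformal map shows that $24\mathcal A(\gamma)$ is the Loewner energy of $\gamma$ \cite{J22,JV}, whatever the potential. For an arc with two regular endpoints, $\sum\kappa_a=\frac1{12}(\frac\beta2+\frac2\beta)-\frac14$, which is the exponent of \cite{BG1} once the factor $1/n!$ is taken into account. At an outpost with $p_a=2$ we have $\mathcal M_a(1)\asymp n^{(1-\beta)/2}$, in agreement with \cite{FGSW}.

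The simplest singular example is the Gross--Witten--Wadia point, $\gamma=\T$ and $V(e^{i\theta})=-\cos\theta$. It has one interior zero, with $p=3$, and so its free energy contains the term
\[
\frac{(\beta-2)^2}{6\beta}\log n .
\]
This term is absent at $\beta=2$, where comparison with \cite{BDJ} gives $C_2(3)=\log F_2(0)$ in terms of the Tracy--Widom distribution $F_2$.

\begin{rem}
The constants $C_\beta$ are constructed as limits of expectations for the $\mathrm{Sine}_\beta$ process. Selberg's integral determines $C_\beta(\frac32,\frac32)$. We do not evaluate the others in general, and we do not prove that $C_\beta(p,p')$ splits into two endpoint terms. The potential is fixed, so double scaling limits are not covered.
\end{rem}

\section{Equilibrium parametrization near special points}

\subsection{Normal forms and reference gases}

\begin{prop}\label{normal}
There are finitely many special points. Near an interior zero there is an analytic coordinate $t$ on $\gamma$ in which $d\mu=|t|^{p-1}dt$. Near an endpoint there is one in which $d\mu=t_+^{p-1}dt$ and $V_{\rm eff}=\frac\pi pt_-^p$.
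\end{prop}
\begin{proof}
In an analytic parameter $s$, the logarithmic kernel changes by an analytic function. Hence $\mu$ satisfies the Euler--Lagrange conditions of an analytic potential on a union of real intervals, or on $\T$. For such a problem, there is locally a real-analytic $Q\not\equiv0$ with $\pi\,d\mu/ds=\sqrt{Q_-}$ and $|dV_{\rm eff}/ds|=\sqrt{Q_+}$, and the possible exponents are those listed above \cite{DKM,KM}. The special points are zeros of $Q$. At such a point, $\sqrt{|Q|}=\pi|s|^{p-1}h(s)$ with $h>0$ analytic, and we define $t$ by $|t|^{p-1}dt=|s|^{p-1}h(s)\,ds$.
\end{proof}

Let $\nu$ be a measure of mass $n$ on a curve. Its arc-length density is also denoted by $\nu$. With $\lambda=\sum_k\delta_{z_k}-\nu$, define
\begin{equation}\label{Zhat}
\widehat Z(\nu,W,u)=\frac{e^{\vt\int\log\nu\,d\nu}}{c_\beta^n\,n!}\int\exp\Big(-\frac\beta2\En(\lambda)+\lambda(u)-\sum_kW(z_k)\Big)\prod_k|dz_k| .
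\end{equation}
If $\nu$ has masses $n_j$ on several curves, we put $n_j$ particles on the $j$th curve and replace $n!$ by $\prod n_j!$. For uniform $\nu$ on $\T$, the circular Selberg integral and Stirling's formula give
\begin{equation}\label{selberg}
\widehat Z(\nu,0,0)\to\sqrt{\beta/2}.
\end{equation}
The integrand of \eqref{Zn} is $e^{-\beta n^2I/2}$ times that of \eqref{Zhat}, with $\nu=n\mu$, $W=\beta nV_{\rm eff}$ and $u=0$.
\medbreak

Once and for all, we fix a \emph{profile} $(\mathsf w,\mathsf W)$ for each odd $p\ge1$ and for each pair $(p,p')$ of endpoint exponents. In all cases $\mathsf w(t)=1$ for $|t|\ge1$ and $\int_{-1}^0\mathsf w=\int_0^1\mathsf w=1$.
\begin{itemize}
\item For odd $p$, $\mathsf w=|t|^{p-1}$ near $0$, $\mathsf w$ is smooth and positive elsewhere, and $\mathsf W=0$. For $p=1$ we take $\mathsf w\equiv1$, and we treat this as an interior zero.
\item For $(p,p')$, $\mathsf w$ vanishes on the \emph{gap} $[-\frac12,\frac12]$ and is smooth and positive outside it. The function $\mathsf W$ vanishes outside the gap and is smooth and positive inside it. At a small distance $s$ from the right end, $\mathsf w=s^{p-1}$ outside and $\mathsf W=\frac{\beta\pi}ps^p$ inside. The same holds with $p'$ at the left end.
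\end{itemize}
Fix finitely many points $e^{2\pi i\theta_a}\in\T$, at least one, and attach a profile to each, with at most one gap in total. Let $\ell=L/n\le\ell_0$, where $\ell_0$ is a small constant. The \emph{reference gas} on $\T$ is defined by
\[
d\nu=L\,\mathsf w(t)\,dt,\qquad W=L\,\mathsf W(t),\qquad t=(\theta-\theta_a)/\ell\in[-1,1],
\]
and by $d\nu=n\,d\theta$, $W=0$ elsewhere. Thus each profile involves about $2L$ particles. We write $\widehat Z_{n,L}=\widehat Z(\nu,W,0)$.

We will work with three kinds of gases.
\begin{itemize}
\item[(a)] A reference gas with $L_0\le L\le\ell_0n$, where $L_0$ is a large constant.
\item[(b)] The gas \eqref{Zn} tilted by $e^{\sum g(z_k)}$. Here we put $L=n$.
\item[(c)] An interpolating gas, again with $L=n$. Take $q$ independent reference gases on $q$ copies of $\T$, with $n_j\asymp n$ particles and $\ell=\ell_0$. Let $T$ be a fixed smooth parametrization of $q$ disjoint Jordan curves by these circles. Let $u$ be a function on the curves, each of whose $C^k$ norms is bounded by a power of $\log n$. Define the smooth kernel $\mathcal R$ by $\En(T_*\rho)=\sum_j\En(\rho_j)+\mathcal R(\rho,\rho)$, and put $u_1=u\circ T+\vt\log|T'|$. For $s\in[0,1]$, tilt the product measure by
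\begin{equation}\label{tilt}
\exp\Big(-\frac{s\beta}2\mathcal R(\lambda,\lambda)+s\lambda(u_1)\Big).
\end{equation}
\end{itemize}
For $s=1$, a change of variables shows that the expectation of \eqref{tilt} is $\widehat Z(T_*\nu,W\circ T^{-1},u)$ divided by $\prod_j\widehat Z_{n_j,\ell_0n_j}$.

\subsection{Tame gases}

Let $\mathbb X$ be a disjoint union of $q$ circles $\R/n_j\Z$ with $n_j\asymp n$. Let $\PP_0$ be the law of independent circular $\beta$-ensembles with $n_j$ points on these circles. Write $\lambda=\sum\delta_{x_k}-dx$ and $\zeta_0(x)=e^{2\pi ix/n_j}$. Let $\En_0$ and $U_0$ be the energy and potential for the kernel that equals $-\log|\zeta_0(x)-\zeta_0(y)|$ on each circle and zero between circles. Then $\PP_0$ has density $p_0\propto e^{-\beta\En_0(\lambda)/2}$.

Let $A\subset\mathbb X$ be a set of \emph{marked points} at mutual distances $\ge cn$, with at least one on each circle. For $L_0\le L\le n$, put
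\[
d(x)=\operatorname{dist}(x,A)+L^{-20},\qquad\tau=(1+d/L)^{-1/2},\qquad
\Lambda=1+\sup_{a\in A,\,x}\frac{|\lambda([a,x])|}{(1+|x-a|/L)^{1/4}} .
\]
We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le(\log L)^CY$. The letter $\eps$ denotes a positive constant that may decrease from line to line. \emph{All constants are independent of both $n$ and $L$.}

A function $f$ on $\mathbb X$ and a kernel $G$ on $\mathbb X^2$ are called \emph{tame} if, for all $k,l\ge0$,
\[
f^{(k)}\prec d^{-k}\tau,\qquad \partial_x^k\partial_y^lG\prec d(x)^{-k}d(y)^{-l}\tau(x)\tau(y).
\]
Every estimate below uses only finitely many of these bounds. Integration by parts, after a partition of unity on the scale $n$, gives
\begin{equation}\label{ibp}
|\lambda(f)|\le C\Lambda\int\Big(|f'|+\frac{|f|}{L+d}\Big)\tau^{-1/2}dx .
\end{equation}
Hence $\lambda(f)\prec\Lambda$ and $G(\lambda,\lambda)\prec\Lambda^2$ for tame $f$ and $G$.

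Partition $\mathbb X$ into \emph{Whitney intervals}, of length comparable to $d$. Localize a tame $G$ smoothly to products of such intervals and expand each piece in a Fourier series. Since the $H^{1/2}$ seminorm is scale invariant, we find that the trace norm of $G$ relative to $\En_0$ is $\prec1$.

\begin{defi}
A \emph{tame gas} is a probability measure $\PP=F\,\PP_0/\E_0F$ with
\begin{equation}\label{F}
F=\exp\Big(-\frac\beta2G(\lambda,\lambda)+\lambda(f)-\sum_kW(x_k)+O(\Lambda/L)\Big).
\end{equation}
Here $f$ and the symmetric kernel $G$ are tame, $W\ge0$ is supported in $\{d\le1\}$ with $\int W\,dx\le1$, and
\begin{equation}\label{grunsky}
\En_0(\rho)\prec\En_G(\rho):=\En_0(\rho)+G(\rho,\rho)
\end{equation}
for all smooth $\rho$ with zero mass on each circle. Fix a smooth $\chi$ that equals $1$ on $(-\infty,0.6]$ and $0$ on $[0.9,\infty)$, and put $\chi_a(x)=\chi(\log|x-a|/\log L)$. A marked point $a$ is called \emph{free} if $\En_G(d\chi_a)\le C/\log L$.
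\end{defi}

Condition \eqref{grunsky} replaces the strengthened Grunsky inequality of \cite{JW}. The loss of a power of $\log L$ is what allows us to include gaps.

\begin{prop}\label{tame}
The gases (a), (b) and (c) are images of tame gases, with one marked point for each gap and each interior zero. The interior zeros are free. In case (a), $\widehat Z_{n,L}$ equals $\E_0F$ times the left side of \eqref{selberg}.
\end{prop}
\begin{proof}
Consider (a). We first make the density positive. Put $\eta=L^{-21}$.
\begin{itemize}
\item Near an interior zero, replace $|t|^{p-1}$ by $\eta_a^{p-1}h(t/\eta_a)$. Here $\eta_a^p=\eta$, and $h>0$ is smooth, even and equal to $|t|^{p-1}$ for $|t|\ge1$.
\item Near an endpoint, replace $t_+^{p-1}$ in the same way, now with $\eta_a^{p+1}=\eta$, $h(t)=t^{p-1}$ for $t\ge1$ and $h(t)=t^{-2}$ for $t\le-1$. Continue through the middle of the gap by $\eta$ times a fixed positive function.
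\end{itemize}
Restore the mass of each half of the profile by a multiple of a fixed bump. Altogether, $\mathsf w$ changes by $O(L^{-4})$. Call the new measure $\tilde\nu$. Let $\zeta$ be its equilibrium parametrization, so that $\zeta_*dx=\tilde\nu$ and $\zeta=\zeta_0$ outside the profiles. Let $A$ consist of the preimages of the centres of the profiles. At distance $s$ from the nearest special point $a$, the density varies on the scale $s+\eta_a$, and an arc of that size has mass comparable to $d$. Therefore
\begin{equation}\label{symbol}
|\partial^k\log(\zeta'/\zeta_0')|\le C_kd^{-k}\quad(k\ge1),\qquad L^{-C}\le|\zeta'/\zeta_0'|\le L^C .
\end{equation}
The gap has $\tilde\nu$-mass $O(L^{-3})$, so $W\circ\zeta$ is as required.

In the variable $t$, the potential of $\tilde\nu-\nu$ has a derivative that is $O(L^{-3})$ in $L^2$ and decays like $t^{-2}$. By \eqref{ibp}, replacing $\nu$ by $\tilde\nu$ in \eqref{Zhat} changes the exponent by $O(\Lambda/L)$. The substitution $z=\zeta(x)$ then gives \eqref{F} and the last assertion, with
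\[
G(x,y)=\log\Big|\frac{\zeta_0(x)-\zeta_0(y)}{\zeta(x)-\zeta(y)}\Big|,\qquad f=\vt\log|\zeta'/\zeta_0'| .
\]
By \eqref{symbol}, $f$ is tame, and $G$ satisfies the tame bounds when $x,y$ lie in equal or adjacent Whitney intervals. For other pairs we use $|\zeta(x)-\zeta(y)|\ge c|\zeta'(x)|d(x)+c|\zeta'(y)|d(y)$, and the same bound for $\zeta_0$. The factors $\tau$ come from two facts: $G=0$ if both points are outside the profiles, and $G$ gains a factor $L/|x-y|$ if $|x-y|\ge10L$.

To prove \eqref{grunsky}, let $h$ be a primitive of $\rho$. By the Douglas formula, $\En_G(\rho)$ is a multiple of
\[
\iint|h(x)-h(y)|^2\frac{|\zeta'(x)\zeta'(y)|}{|\zeta(x)-\zeta(y)|^2}\,dxdy,
\]
and $\En_0(\rho)$ is the same multiple of this integral for $\zeta_0$. The two weights are comparable on equal or adjacent Whitney intervals, and equal when both points are outside the profiles. In any other pair with $|x-y|\le10L$, join $x$ to $y$ by a chain of $O(\log L)$ adjacent intervals. If $|x-y|>10L$, join instead each point that lies in a profile to an interval just outside that profile. The Cauchy--Schwarz inequality along these chains gives \eqref{grunsky}.

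At an interior zero, $\chi_a\circ\zeta^{-1}$ is a logarithmic cut-off in $|t|$. Its radial extension has Dirichlet integral $O(1/\log L)$, so $a$ is free.

In cases (b) and (c) we have $\tau\asymp1$, and the same construction applies, using Proposition \ref{normal} in case (b). Any number of gaps is allowed here. The fixed curves add a smooth kernel to $G$. This is a compact perturbation that keeps the energy strictly positive, so it changes $\En_G$ by a bounded factor, uniformly in $s$.
\end{proof}

\section{Proofs of the main results}

\subsection{Strategy}

As in \cite{CJ,JW}, and in the decoupling of cuts in \cite{Sh,BG2}, we interpolate between the gas and a product of reference gases. The derivative along the interpolation involves two moments of linear statistics, which we compute by changes of variables in the manner of \cite{J88,BFG,BLS}. There are two new difficulties.

First, the reference gases are not exactly solvable. However, changing $L$ is itself a transport. We will follow $\log\widehat Z_{n,L}$ from $L\asymp n$ down to a constant $L$, with errors that are summable over dyadic $L$. For constant $L$ we can let $n\to\infty$.

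Second, a smooth transport cannot carry mass through an interior zero. This is a source of the constraints in \cite{BLS}. We will carry whole particles across by a discrete move, and then reach fractional masses by analytic interpolation.

Call $\psi:\mathbb X\to\R$ a \emph{shift} if $\psi\prec1$, $\psi$ is tame up to an additive constant on each circle, and $\psi'=0$ on $\{d\le\sqrt L\}$.

\begin{thm}\label{shift}
Consider a tame gas and a shift $\psi$ that vanishes at all marked points that are not free. Then $\En_G(\lambda,d\psi)$ has mean $\frac1\beta\int f\,d\psi+O(L^{-\eps})$ and variance $\frac1\beta\En_G(d\psi)+O(L^{-\eps})$.
\end{thm}

We use three known facts about the circular $\beta$-ensemble.
\begin{itemize}
\item[(C1)] For a real trigonometric polynomial $f$ on $\T$, $\log\E e^{\lambda(f)}\to\D_\T(f)/\beta$. See \cite{J88} or \cite[Thm. 2.3]{JW}.
\item[(C2)] Let $\alpha_0,\alpha_1,\dots$ be independent and rotation invariant, with $|\alpha_k|^2\sim\mathrm{Beta}(1,\frac\beta2(k+1))$. Let $\alpha$ be independent of these and uniform on $\T$. Let $\Phi_k$ be the monic polynomials with $\Phi_{k+1}^*=\Phi_k^*-\alpha_kz\Phi_k$. Then the zeros of $P_n=\Phi_{n-1}^*-\alpha z\Phi_{n-1}$ form the ensemble with $n$ points. See \cite{KN} and \cite[\S1.2]{CN}.
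\item[(C3)] The ensemble on $\R/n\Z$ converges locally in law to a point process, $\mathrm{Sine}_\beta$ \cite{KS}.
\end{itemize}

\subsection{Proof of Theorem \ref{shift}}

\subsubsection{Rigidity}

Let $\mathcal G$ be the centred Gaussian field with $\operatorname{Var}\mathcal G(f)=\frac2\beta\D_\T(f)$, independent on different circles. The next result rests on the observation of \cite{CN} that $\log\Phi_k^*$ has a Gaussian limit.

\begin{prop}\label{convex}
Under $\PP_0$, on an extended probability space, $\lambda=\lambda^\flat+db$ with $|b|\le\frac12$ and $\lambda^\flat$ smooth. Moreover,
\[
\E_0\Psi(\lambda^\flat(f_1),\dots,\lambda^\flat(f_k))\le\E\Psi(\mathcal G(f_1),\dots,\mathcal G(f_k))
\]
for all convex $\Psi\ge0$ and $f_i\in H^{1/2}$. For every interval $J$,
\begin{equation}\label{count}
\PP_0(|\lambda(J)|>t)\le Ce^{-ct^2/\log(2+|J|)} .
\end{equation}
\end{prop}
\begin{proof}
We have $\lambda=-\frac1\pi d\operatorname{Im}\log P_n$. Put $\lambda^\flat=-\frac1\pi d\operatorname{Im}\log\Phi_{n-1}^*$. Since $|z\Phi_k/\Phi_k^*|\le1$ on the closed disc, the argument of $P_n/\Phi_{n-1}^*$ lies in $[-\frac\pi2,\frac\pi2]$. This gives $b$. By rotation invariance and the mean value property,
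\[
\E[\log P_m(z)\mid\alpha_0,\dots,\alpha_{n-2}]=\log\Phi_{n-1}^*(z),\qquad m\ge n,\ |z|<1.
\]
Apply Jensen's inequality and let $m\to\infty$, using (C1). This proves the inequality for trigonometric polynomials and Lipschitz $\Psi$, and the general case follows by approximation.

In particular, $\log\E_0e^{\lambda(f)}\le\D_\T(f)/\beta+\frac12\int|f'|$. Squeezing $\mathbf 1_J$ between trapezoids with unit ramps gives \eqref{count}.
\end{proof}

A union bound yields $\PP_0(\Lambda>t)\le CLe^{-ct^2/\log L}$, and so $\log\E_0e^{t\Lambda}\prec1+t^2$.

\begin{prop}\label{rigid}
For a tame gas there is $\delta>0$ with $\delta^{-1}\prec1$ such that $\log\E_0F\prec1$ and $\log\E_0F^{1+\delta}\prec1$. Consequently
\begin{equation}\label{renyi}
\PP(B)\le e^{(\log L)^C}\,\PP_0(B)^{\delta/2}
\end{equation}
for every event $B$. Moreover, $\log\E e^{\Lambda}\prec1$ and $\log\E e^{\sum W(x_k)}\prec1$.
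\end{prop}
\begin{proof}
The lower bound on $\E_0F$ follows from Jensen's inequality. For the upper bound, note that $G(\lambda,\lambda)=G(\lambda^\flat,\lambda^\flat)+O_\prec(\Lambda)$ by \eqref{ibp}. Let $-k_i$ be the negative eigenvalues of $G$ relative to $\En_0$, and let $f_i$ be the potentials of the normalized eigenvectors. Then
\[
Fe^{\sum W(x_k)}\le\exp\Big(\frac\beta2\sum_ik_i\lambda^\flat(f_i)^2+O_\prec(\Lambda)\Big).
\]
We have $\sum k_i\prec1$, and \eqref{grunsky} gives $k_i\le1-2\delta$ with $\delta^{-1}\prec1$. The variables $\sqrt\beta\,\mathcal G(f_i)$ are independent standard Gaussians. By Proposition \ref{convex},
\[
\log\E_0\exp\Big((1+2\delta)\frac\beta2\sum_ik_i\lambda^\flat(f_i)^2\Big)\le-\frac12\sum_i\log\big(1-(1+2\delta)k_i\big)\prec1 .
\]
H\"older's inequality now gives $\log\E_0(Fe^{\sum W})^{1+\delta}\prec1$. All the claims follow from this and H\"older's inequality.
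\end{proof}

\subsubsection{Spatial averages}

We write $X-y$ for the configuration $X$ seen from $y$. A function $h$ of configurations is called \emph{$M$-local} if it takes values in $[0,1]$, depends only on the points in $[-2M,2M]$, and changes by at most $M^{10}t$ when every point moves by at most $t$.

\begin{prop}\label{avg}
There is $c_0>0$ such that, for all large $N\le C\sqrt n$, for $M=N^{c_0}$ and for $M$-local $h$,
\[
\PP_0\Big(\Big|\frac1N\int_0^Nh(X-y)\,dy-\E_0h\Big|>N^{-1/5}\Big)\le e^{-M}.
\]
\end{prop}
\begin{proof}
Order the points of the circle as $0\le x_1<x_2<\dots$, and let $g_j=x_{j+1}-x_j$ with cyclic indices. Let $\Omega$ be the event that $|\lambda(J)|\le M$ for all intervals $J\subset[-3N,3N]$. By \eqref{count}, $\PP_0(\Omega^c)\le e^{-2M}$. On $\Omega$ we have $g_j\le M$ for $|j|\le2N$, and
\[
\int_0^Nh(X-y)\,dy=\sum_{1\le j\le N}\int_0^{g_j}h(X-x_j-t)\,dt+O(M).
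\]
The $j$th term is an $M^C$-Lipschitz function of the $g_i$ with $|i-j|\le5M$. Suppose that the averages for $X,X'\in\Omega$ differ by at least $N^{-1/4}$. By the Cauchy--Schwarz inequality, $\sum_{|j|\le2N}(g_j-g_j')^2\ge N^{1/2}M^{-C}$.

Every factor $\sin^\beta(\pi(x_k-x_i)/n)$ of $p_0$ is log-concave. For neighbouring points, its logarithm has second derivative at most $-\beta/g_j^2$. Hence
\[
p_0\big(\tfrac12(X+X')\big)^2\ge p_0(X)p_0(X')\exp(N^{1/2}M^{-C}).
\]
By the Pr\'ekopa--Leindler inequality, two subsets $B,B'$ of $\Omega$ on which the averages are $N^{-1/4}$ apart satisfy $\PP_0(B)\PP_0(B')\le\exp(-N^{1/2}M^{-C})$. For small $c_0$, this gives concentration around the median, and hence around the mean.
\end{proof}

\subsubsection{Shifting the counting function}

Put $Y_\psi=\beta\En_G(\lambda,d\psi)+\frac\beta2\En_G(d\psi)-\int f\,d\psi$. We will show that, for all tame gases and all $\psi$ as in Theorem \ref{shift},
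\begin{equation}\label{laplace}
\E e^{-Y_\psi}=1+O(L^{-\eps}).
\end{equation}
The theorem follows by applying \eqref{laplace} to $\pm L^{-\eps/3}\psi$ and expanding to second order. The remainder is controlled by Proposition \ref{rigid}.

The potential $U_0^{d\psi}$ is a multiple of the conjugate function of $\psi$. Decomposing $\psi$ into dyadic bumps shows that this potential is tame up to constants, with $k$th derivative $\prec(\sqrt L+d)^{-k}\tau$. So tilting a tame gas by $e^{-Y_\psi}$ gives another tame gas, in which only $f$ has changed. If $Y'$ refers to the tilted gas, then $Y_{\psi_1+\psi_2}=Y_{\psi_1}+Y'_{\psi_2}$. We may therefore prove \eqref{laplace} for a sum of $O_\prec(1)$ shifts one summand at a time.
\medbreak

\emph{Step 1: $\psi=0$ on $A$.} For an arbitrary shift, define $\Phi$ by $\Phi^{-1}(x)=x+\psi(x)$. The fluctuation measure of $\Phi X$ is $\Phi_*\lambda+d\psi$, and its energy is
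\[
\En_0(\lambda)+G_\Phi(\lambda,\lambda)+\sum_k\log\Phi'(x_k)+2\lambda(U_0^{d\psi}\circ\Phi)+\En_0(d\psi),
\]
where $G_\Phi(x,y)=\log|\zeta_0(x)-\zeta_0(y)|-\log|\zeta_0(\Phi x)-\zeta_0(\Phi y)|$. We have $G_\Phi\prec(\sqrt L+d(x)+d(y))^{-1}$, with the corresponding bounds on derivatives. Thus $G_\Phi$ is $L^{-1/2}$ times a tame kernel. Likewise, $\log\Phi'$ and $U_0^{d\psi}\circ\Phi-U_0^{d\psi}$ are $L^{-1/2}$ times tame functions, and $\int\log\Phi'=O(\int\psi'^2)\prec L^{-1/2}$. Therefore
\begin{equation}\label{transport}
p_0(\Phi X)\prod_k\Phi'(x_k)=p_0(X)\exp\Big(-\beta\En_0(\lambda,d\psi)-\frac\beta2\En_0(d\psi)+O_\prec(\Lambda^2/\sqrt L)\Big).
\end{equation}

Now suppose that $\psi=0$ on $A$. Then $X'=\Phi X$ agrees with $X$ on $\{d\le\sqrt L/2\}$, and $\Lambda(X')\prec\Lambda(X)\prec\Lambda(X')$. For every tame $f_1$,
\begin{equation}\label{move}
\lambda_{X'}(f_1)=\lambda_X(f_1)+\int f_1\,d\psi+O_\prec(\Lambda/\sqrt L).
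\end{equation}
Apply this to $f$, and to $G$ in each variable. Together with \eqref{transport}, it shows that the substitution turns $Fp_0$ into $Fp_0\exp(-Y_\psi+O_\prec(\Lambda^2/\sqrt L))$. Both $F$ and $Fe^{-Y_\psi}$ define tame gases. By Proposition \ref{rigid}, the event $\Lambda>L^{1/8}$ carries a fraction $O(1/L)$ of either integral. This proves \eqref{laplace}.
\medbreak

\emph{Step 2: moving one particle across a marked point $a$.} Let $N=\sqrt L$ and $M=N^{c_0}$. Let $\psi$ be a smooth plateau, equal to $1$ for $|x-a|\le3N$ and to $0$ for $|x-a|\ge4N$.

For a configuration $X$ on the line and $t\in[0,1)$, form $X^t$ by moving the points in $[0,\infty)$ one unit to the right and adding a point at $t$. Put
\[
\Delta(X,t)=\tfrac12\En\big(\lambda_{X^t}|_{[-M,M+1]}\big)-\tfrac12\En\big(\lambda_X|_{[-M,M]}\big).
\]
Let $D$ be the smaller of $\operatorname{dist}(X,\{0,\pm M\})$ and $\operatorname{dist}(t,\{0,1\})$. Set $c(X,t)=\min(1,(MD-1)_+)$ if $X$ has at most $3M$ points in $[-M,M]$, and $c(X,t)=0$ otherwise. Define the Metropolis weights
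\[
k_\pm(X,t)=c(X,t)\min(1,e^{\mp\beta\Delta(X,t)}),\qquad h_+(X)=\int_0^1k_+(X,t)\,dt,\qquad h_-(X^t)=k_-(X,t).
\]
We set $h_-=0$ on configurations that do not have exactly one point in $[0,1)$. Interactions on the same side of $0$ cancel in $\Delta$, so $h_\pm$ are $M$-local.

We claim that $\E_0h_\pm\ge c>0$. By integration by parts, $|\Delta|$ is bounded in terms of the supremum of $|\lambda([0,x])|(1+|x|)^{-1/4}$ and the distances from $X$ to $0$ and from $t$ to $\{0,1\}$, uniformly in $M$. This supremum is tight by \eqref{count}, and an interval of length $s$ contains a point with probability at most $s$. It remains to bound from below the probability of exactly one point in $[0,1)$. This probability equals $\E(g_1\wedge1+g_2\wedge1-1)_+$, where $g_1,g_2$ are the gaps next to a uniformly chosen point. These gaps are jointly log-concave with mean $1$. Gr\"unbaum's inequality gives $\PP(g_1+g_2\ge2)\ge1/e$ and $\PP(g_i\ge1)\ge1/e$. By log-concavity, $\PP(g_i\ge\frac1{10})\ge e^{-1/10}$. The claim follows.

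Now take $y\in J_-=a+[-2N,-N]$, $y'\in J_+=a+[N,2N]$ and $t\in[0,1)$. Suppose that $X$ has exactly one point $y'+t'$ in $[y',y'+1)$. Remove it, move the points of $[y,y')$ one unit to the right, and add a point at $y+t$. Call the result $X^\sharp$. The map $(X,t)\mapsto(X^\sharp,t')$ preserves Lebesgue measure, and
\begin{equation}\label{block}
\tfrac12\En_0(\lambda_{X^\sharp})-\tfrac12\En_0(\lambda_X)=\Delta(X-y,t)-\Delta(X^\sharp-y'-1,t')+O(\Lambda^2/M).
\end{equation}
To see this, note that the translated arc and the fixed arc keep their self-energies. Their mutual interaction changes by a kernel whose $k$th derivatives are $O(|x-x'|^{-1-k})$. The inserted and removed unit intervals are neutral, so their potentials obey the same bounds. By integration by parts, the pairs that are not both within $M$ of the same cut contribute $O(\Lambda^2/M)$. The remaining pairs give the two terms $\Delta$, with an error $O(\Lambda^2M^2/n^2)$ from the curvature of the circle.

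Since $k_+=e^{-\beta\Delta}k_-$, we obtain from \eqref{block} the approximate detailed balance relation
\begin{equation}\label{balance}
p_0(X)\,k_+(X-y,t)\,h_-(X-y')=e^{O(\Lambda^2/M)}p_0(X^\sharp)\,h_-(X^\sharp-y)\,k_+(X^\sharp-y'-1,t').
\end{equation}
Put $X'=\Phi X^\sharp$, with $\Phi$ as in Step 1. On $|x-a|\le3N-1$, the map $\Phi$ is translation by $-1$. So $X'$ agrees with $X$ on $\{d\le N/2\}$, and \eqref{move} holds again. Also, $\En_0(\lambda_{X^\sharp}-\lambda_X,d\psi)=O(\Lambda/N)$.

Let $\bar h(J)$ denote the average of $h(X-y)$ over $y\in J$. Multiply \eqref{balance} by $F(X')$, use \eqref{transport} for $X^\sharp$ and \eqref{move}, and integrate over $X,t,y,y'$. We find that each of
\[
\E_0\big[Fe^{-Y_\psi}\,\bar h_+(J_-)\,\bar h_-(J_+)\big]\qquad\text{and}\qquad\E_0\big[F\,\bar h_-(J_--1)\,\bar h_+(J_+)\big],
\]
when restricted to $\Lambda\le M^{1/4}$, is at most $1+O(L^{-\eps})$ times the other. By \eqref{renyi} and Proposition \ref{avg}, under either tame gas the following holds with probability $1-O(1/L)$: $\Lambda\le M^{1/4}$, and the product of the two averages is $\E_0h_+\,\E_0h_-+O(N^{-1/5})$. Cancelling this constant proves \eqref{laplace} for the plateau. Together with Step 1, this gives \eqref{laplace} for all shifts that are integer-valued on $A$.
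\medbreak

\emph{Step 3: fractional values at a free point $a$.} It remains to treat $s\chi_a$ with $0<s<1$. The function $\Psi(z)=\E e^{-Y_{z\chi_a}}$ is entire. Since $a$ is free, $\sigma^2:=\beta\En_G(d\chi_a)\le\eta:=C/\log L$. Let $R$ be a half-integer within $1$ of $2/\eta$. By Steps 1 and 2, $\Psi(k)=1+O(L^{-\eps})$ for all integers $|k|\le R+1$. The function $\Psi(z)e^{\sigma^2z^2/2}$ is a Laplace transform, and so it is log-convex on $\R$. Hence $|\Psi(x+iy)|\le3e^{\eta y^2/2}$ for $|x|\le R$. Integrate
\[
\frac{\sin\pi s}{\sin\pi z}\cdot\frac{\Psi(z)-1}{z-s}\,e^{-\eta(z-s)^2}
\]
around the rectangle $|x|\le R$, $|y|\le1/\eta$. On the boundary, this function is $O(e^{-|y|-\eta(x-s)^2})$, which is $O(e^{-1/\eta})=O(L^{-\eps})$. The residues at the integers add up to $O(L^{-\eps})$, and the residue at $s$ is $\Psi(s)-1$. This proves \eqref{laplace}, and with it Theorem \ref{shift}. \qed

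\subsection{The free energy of the reference gases}

At a special point $a$ of a density $\nu$, define $r_a$ by $\nu(z)\sim|z-a|^{p_a-1}r_a^{-p_a}$. For $\nu=n\mu$ this is the earlier definition. Let $t$ be the coordinate in which $\nu$ is a pure power, scaled so that $|t'(a)|=1$. The \emph{truncated density} $\nu^r$ is obtained by multiplying $\nu$ by $\max(1,r_a/|t|)^{p_a-1}$ near each $a$.

In the next proposition we consider a gas of type (a) or (c). The symbols $\En$ and $U$ refer to its own kernel, which includes $s\mathcal R$ in case (c). Let $S^\circ$ be the support of $\nu$, and let $\varrho$ be the distance to the special points. Put $\varphi=su_1-\vt\log\nu^r$, with $u_1=0$ in case (a). Let $m\in\Hs(S^\circ)$ be the maximizer in \eqref{var}.

\begin{prop}\label{gauss}
Let $\psi$ be continuous and zero off $S^\circ$. Suppose that $|\psi|\le C_0$, that $|\psi-c|\le C_0\ell/\varrho$ for some constant $c$, and that
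\begin{equation}\label{adm}
|\psi^{(k)}|\le C_k\,\varrho^{-k}\min\big((\varrho/\ell)^{1/2},\ell/\varrho\big),\qquad k\ge1.
\end{equation}
Suppose that $|h'|\le C_0/\ell$ and that $h-U^{d\psi}$ is constant on each component of $S^\circ$. Then
\[
\E\lambda(h)=m(h)+O(L^{-\eps}),\qquad\operatorname{Var}\lambda(h)=\frac1\beta\int h\,d\psi+O(L^{-\eps}).
\]
The errors are polynomial in finitely many $C_k$.
\end{prop}
\begin{proof}
The last assertion follows by homogeneity. Since $\beta U^m-\varphi$ is locally constant on $S^\circ$, we have $m(h)=\frac1\beta\int\varphi\,d\psi$. Also $\int h\,d\psi=\En(d\psi)$.

Let $p$ be the largest exponent. By Privalov's theorem, $h-U^{d\psi}-\text{const}=O((\varrho/\ell)^{1/2})=O((W/L)^{1/2p})$ in a gap. A gap contains $O(\Lambda)$ particles. By Proposition \ref{rigid}, $\lambda(h)-\lambda(U^{d\psi})$ is therefore $O(L^{-\eps})$ in $L^2(\PP)$.

Use a smooth cut-off to write $\psi=\psi_1+\psi_2$, where $\psi_1$ equals $\psi(a)$ on the part of $\{d\le\sqrt L\}$ near $a$, and $\psi_1=\psi$ on $\{d\ge2\sqrt L\}$. Then $\psi_2$ is a sum of bumps of dyadic widths $\varrho\le C\ell L^{-1/2p}$ and heights $O((\varrho/\ell)^{1/2})$. The potential of a bump has total variation of the order of its height, and it decays like the inverse distance. By \eqref{ibp}, $\lambda(U^{d\psi_2})=O(\Lambda L^{-\eps})$. In the same way, $\En(d\psi_2)$ and $\int\varphi\,d\psi_2$ are $O(L^{-\eps})$.

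Finally, $\psi_1\circ\zeta$ is a shift that vanishes at the gaps. On the support of its derivative, the function $f$ in \eqref{F} equals $\varphi\circ\zeta+O(1/L)$, up to a constant on each circle. The result now follows from Theorem \ref{shift}.
\end{proof}

For the logarithmic kernel on one circle, $\psi$ can be found explicitly. If $S^\circ$ is an arc with endpoints $e,e'$, let $R(z)=\sqrt{(z-e)(z-e')}$, cut along $S^\circ$. If $S^\circ=\T$, let $R=1$ inside and $R=-1$ outside. Let $R_+$ be the boundary value from inside. For $\xi\notin\T$, put
\[
h_\xi(z)=\frac1{z-\xi},\qquad\psi_\xi(z)=\frac i\pi\,\frac{R_+(z)}{R(\xi)(z-\xi)}\mathbf 1_{S^\circ}(z).
\]
On $\T$ we have $U^{d\psi}(z)=\mathrm{p.v.}\int\psi(z')\frac{dz'}{z'-z}+\text{const}$. Apply the Plemelj formulas to the function $(R(z)/R(\xi)-1)/(z-\xi)$, which is analytic off $S^\circ$. They show that $U^{d\psi_\xi}-h_\xi$ is constant on $S^\circ$, and that
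\begin{equation}\label{cov}
\int h_\xi\,d\psi_\xi=-\frac{R''(\xi)}{2R(\xi)}=\frac18\big(h_\xi(e)-h_\xi(e')\big)^2 .
\end{equation}
Here and below, expressions that involve $e,e'$ are zero if $S^\circ=\T$. Suppose that $\xi$ is within $O(\ell)$ of a special point. Then the real and imaginary parts of $\ell\psi_\xi$ and $\ell h_\xi$ satisfy the hypotheses of Proposition \ref{gauss}, with $C_k$ polynomial in $\ell/\operatorname{dist}(\xi,\T)$.

Let $v$ be a function on $\T$ supported within $O(\ell)$ of the special points, with $v^{(k)}=O(\ell^{1-k})$. It has an extension to $\C$ with the same kind of support and with $\bar\partial v=O((\operatorname{dist}(\xi,\T)/\ell)^k)$ for every $k$. By the Cauchy--Pompeiu formula,
\begin{equation}\label{CP}
v(z)=\frac1\pi\int\bar\partial v(\xi)h_\xi(z)\,dA(\xi),\qquad
\frac{v(z)-v(z')}{z-z'}=-\frac1\pi\int\bar\partial v(\xi)h_\xi(z)h_\xi(z')\,dA(\xi).
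\end{equation}
Let $D_v(z,z')$ be the real part of the second expression. By \eqref{cov}, its trace as a form on $\Hs(S^\circ)$ is
\begin{equation}\label{trace}
\operatorname{Tr}D_v=\tfrac18\big(D_v(e,e)+D_v(e',e')-2D_v(e,e')\big).
\end{equation}

For a reference gas, define
\[
\mathcal F_{n,L}=\frac1{16}\log\frac{r_er_{e'}}{|e-e'|^2}+\frac1\beta\D_{S^\circ}(\vt\log\nu^r).
\]

\begin{prop}\label{flow}
For $L_0\le L\le\ell_0n$, we have $L\partial_L(\log\widehat Z_{n,L}-\mathcal F_{n,L})=O(L^{-\eps})$.
\end{prop}
\begin{proof}
Put $\mathsf P(t)=\int_0^t\mathsf w$. As $\log L$ increases, $\nu$ is transported by the flow $\dot\theta=\ell\,(t-\mathsf P(t)/\mathsf w(t))$, which vanishes for $|t|\ge1$. Near a special point $t_0$ we have $\mathsf P/\mathsf w=(t-t_0)/p$. We use this formula on both sides of $t_0$, and continue the field smoothly through the gap. The resulting complex vector field $v$ on $\T$ is of the kind used in \eqref{CP}.

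The flow is affine in $\theta$ near the special points. It therefore preserves the truncation factor in $\nu^r$, and it preserves $W$ except where $W\ge cL$. Change variables along the flow in \eqref{Zhat}. By Proposition \ref{rigid}, the particles with $W\ge cL$ contribute $O(1/L)$, and so
\[
L\partial_L\log\widehat Z_{n,L}=\frac\beta2\E D_v(\lambda,\lambda)+\vt\,\E\int D_v(z,z)\,d\lambda(z)+O(1/L).
\]
Represent $D_v(z,z')$ and $\ell D_v(z,z)$ by \eqref{CP}, and apply Proposition \ref{gauss}. The right side becomes
\[
\frac12\operatorname{Tr}D_v+\Big[\frac\beta2D_v(m,m)+\vt\int D_v(z,z)\,dm(z)\Big]+O(L^{-\eps}).
\]
Along the flow, $\log r_e$ and $\log|e-e'|$ change at the rates $D_v(e,e)$ and $D_v(e,e')$. By \eqref{trace}, the first term is thus the derivative of the first term of $\mathcal F_{n,L}$.

For the bracket, pull the maximization problem \eqref{var} back by the flow. The form $\En$ changes at the rate $-D_v$, and $\varphi$ changes at the rate $\vt D_v(z,z)$. The derivative of the maximum is obtained by evaluating these rates at the maximizer $m$, and this gives the bracket.
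\end{proof}

\begin{prop}\label{local}
Under $\PP_0$, the configurations seen from the marked points converge jointly to independent copies of $\mathrm{Sine}_\beta$.
\end{prop}
\begin{proof}
We use an argument of Mermin--Wagner type, as in \cite{FP}. Apply \eqref{transport} with $L=n$ and $\psi=\pm t\chi_a$ for fixed $t$. Since $\En_0(d\psi)\to0$, adding the two signs gives
\[
\E_0\big[\cosh(\beta\En_0(\lambda,d\psi));\ \Lambda\le n^{1/8}\big]\le1+o(1).
\]
So $\En_0(\lambda,d\psi)\to0$ in probability, and $\Phi$ changes $\PP_0$ by $o(1)$ in total variation. The map $\Phi$ is a translation near $a$ and the identity near the other marked points.

Let $h$ be $M$-local for a fixed $M$, and let $H$ be a bounded function of the points within a fixed distance of the other marked points. Then $\E_0[h(X-a)H]=\E_0[h(X-a-t)H]+o(1)$. Average over $t\in[0,N]$, let $n\to\infty$, and then let $N\to\infty$. By Proposition \ref{avg}, $h(X-a)$ and $H$ are asymptotically uncorrelated. Local functions determine the law, so (C3) finishes the proof.
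\end{proof}

\begin{prop}\label{ref}
There are constants $C_a$, depending only on $\beta$ and the profile at $a$, such that for $L=\ell_0n$,
\[
\log\widehat Z_{n,L}=\mathcal F_{n,L}+\frac12\log\frac\beta2+\sum_aC_a+o(1).
\]
For $p=1$, the constant is zero.
\end{prop}
\begin{proof}
First fix $L$ and let $n\to\infty$. Near a marked point, all the ingredients of \eqref{F} converge to limits that depend only on $L$ and the profile. This includes the term $O(\Lambda/L)$, which is the explicit affine function of $\lambda$ from the proof of Proposition \ref{tame}. The kernel $G$ between different marked points tends to zero. By \eqref{ibp}, a smooth cut-off at distance $R$ from $A$ changes $\log F$ by $O_L(\Lambda^2R^{-1/4})$, uniformly in $n$.

By Proposition \ref{local}, $F$ therefore converges in law to a product of independent functionals $F_{a,L}$ of $\mathrm{Sine}_\beta$. By Proposition \ref{rigid}, $F$ is uniformly integrable and $\E_0F$ is bounded below. Hence $\E_0F\to\prod_a\E F_{a,L}\in(0,\infty)$.

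Similarly, $\mathcal F_{n,L}\to\sum_a\mathcal F_{a,L}$, with terms that depend only on $L$ and the profile. For the first term of $\mathcal F_{n,L}$ this is clear. For the second, note that $\log(2\pi\nu^r/n)$ vanishes outside the profiles and is independent of $n$ as a function of $t$. Its energy $\D_{S^\circ}$ is the minimum of the Douglas integral on $\T$ over all extensions to the gap. On functions supported in the profiles, this integral is $1+o(1)$ times the sum of the Douglas integrals on $\R$.

Put $C_{a,L}=\log\E F_{a,L}-\mathcal F_{a,L}$. Proposition \ref{flow} with a single profile gives $C_{a,L'}-C_{a,L}=O(L^{-\eps})$ for $L'\ge L$. So $C_a=\lim_{L\to\infty}C_{a,L}$ exists. Now integrate Proposition \ref{flow} from a fixed $L$ up to $\ell_0n$, use \eqref{selberg}, let $n\to\infty$, and then let $L\to\infty$.
\end{proof}

\subsection{Other representations of the constant term}

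\begin{prop}\label{indep}
The quantity $\mathcal A(S)$ does not depend on the parametrizations $T_j$.
\end{prop}
\begin{proof}
Two choices differ by diffeomorphisms of the circles, and each of these is the end of an isotopy $\Phi_t$ that starts at the identity. Determinants of quadratic forms relative to each other are multiplicative. So replacing $T_j$ by $T_j\circ\Phi_1$ multiplies $\det(I+K)$ by $\det(I+K_1)$, where $K_t$ is the operator of $\Phi_t$. If $v$ is the velocity field of the isotopy, then $-\frac12\partial_t\log\det(I+K_t)=\frac12\operatorname{Tr}D_v$. Integrating \eqref{trace} gives
\[
-\frac12\log\det(I+K_1)=\frac1{16}\log\frac{|\Phi_1'(e)\Phi_1'(e')|\,|e-e'|^2}{|\Phi_1(e)-\Phi_1(e')|^2}.
\]
This cancels the change in the second term of $\mathcal A(S)$.
\end{proof}

\begin{prop}\label{fp}
Let $\varphi=g-\vt\log w$ and $\varphi^r=\varphi+\sum_{a\in S}q_a\log^+(r_a/|t|)$. Then
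\[
\D_S(\varphi^r)=\D_S^{\rm fp}(\varphi)+\sum_{a\in S}q_a^2\Big(\frac12\log\frac1{r_a}+k_a\Big)+o(1),
\]
where $k_a$ depends only on whether $a$ is an endpoint. The same holds if each $r_a$ in $\varphi^r$ is multiplied by $1+o(1)$.
\end{prop}
\begin{proof}
Extend $t$ to a conformal coordinate near $a$, in which $S$ is a line or a half-line. Let $u$ be the harmonic function associated with $\varphi$. Since $u-q_a\log|t|$ has smooth boundary values, its gradient is $O(|t|^{-1/2})$. In particular, the finite part exists.

Let $H$ be harmonic off the line or half-line, with boundary values $\log^+(1/|t|)$, such that $H$ is bounded at infinity and $H+\log|t|$ is bounded at $0$. Then $H$ and $|t||\nabla H|$ are $O(|t|^{-1/2})$ at infinity. With a fixed cut-off $\chi_0$ equal to $1$ near $0$, the function $u+\sum_aq_a\chi_0(t)H(t/r_a)$ has the boundary values required for $\varphi^r$. Its Laplacian off $S$ and its fluxes are $O(\max r_a^{1/2})$. So its Dirichlet integral is $4\pi\D_S(\varphi^r)+o(1)$.

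Split this integral at $|t|=\sqrt{r_a}$. Up to $o(1)$, the outer part is that of $u$. The inner part is, up to $o(1)$,
\[
q_a^2\int_{|t|<r_a^{-1/2}}|\nabla(H+\log|t|)|^2=q_a^2\Big(\pi\log\frac1{r_a}+4\pi k_a+o(1)\Big),
\]
which defines $k_a$. Adding the two parts gives the result.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{clt}}

\emph{Step 1: reduction to fixed particle numbers.} Let $\gamma_j$ be a small neighbourhood of $S_j$ in $\gamma$, and let $\delta>0$ be a small constant. Apply Proposition \ref{rigid} to the gas (b). With probability $1-o(1)$ we have $\Lambda\prec1$ and $n\sum V_{\rm eff}(z_k)\prec1$. On this event, every particle lies in some $\gamma_j$ or within $r_an^\delta$ of an outpost $a$, and the corresponding particle numbers satisfy
\begin{equation}\label{sector}
|n_j-n\mu(S_j)|\le(\log n)^C,\qquad m_a\le(\log n)^C .
\end{equation}
It therefore suffices to sum over such numbers. Fix them, and fix the positions $y_i$ of the $|m|=\sum m_a$ particles near the outposts. All errors below are uniform in these data. Put
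\[
\nu=\sum_j\frac{n_j}{\mu(S_j)}\mu|_{S_j},\qquad\sigma=\nu+\sum_i\delta_{y_i}-n\mu,\qquad s_j=\frac{n_j}{\mu(S_j)}-n .
\]
Then $\sum\delta_{z_k}-n\mu=\lambda+\sigma$, where $\lambda$ is the fluctuation around $\nu$ of the particles in $\bigcup\gamma_j$. On $\gamma_j$, define
\[
u=g-\beta(U^\sigma-s_jV_{\rm eff}),\qquad W=\beta(n+s_j)V_{\rm eff}.
\]
Since $\sigma-s_j\mu$ vanishes near $\gamma_j$, the function $u$ is smooth, with norms $\prec1$. Apart from $-\frac\beta2n^2I$, the exponent of the tilted Boltzmann weight equals
\[
\Big[-\frac\beta2\En(\lambda)+\lambda(u)-\sum_{z_k\in\bigcup\gamma_j}W(z_k)\Big]-\frac\beta2\En(\sigma)+\sigma(g)-\beta n\sum_iV_{\rm eff}(y_i).
\]

Complete the $\gamma_j$ to disjoint smooth Jordan curves, and extend $u$ smoothly. For each $j$, take the reference gas with $n_j$ particles and $\ell=\ell_0$ that has the same exponents as $S_j$ and the same proportions of mass between the special points. If $S_j$ has no special point, use one profile with $p=1$. By Proposition \ref{normal}, the map that matches the distribution functions is linear in the normal coordinates at every special point. It therefore extends to a smooth parametrization $T_j$ of the $j$th curve, independent of $n$. This parametrization carries the reference density to $\nu$ and, after shrinking $\gamma_j$, the reference potential to $W$ on $\gamma_j$.

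We use $T_j$ to define $W$ on the rest of the curve, where $W\ge cn$. By Proposition \ref{rigid}, letting the particles range over the closed curves changes the integral by a factor $1+o(1)$.
\medbreak

\emph{Step 2: interpolation.} Consider the gas (c), and let $h$ be smooth. Since $I+sK$ is uniformly invertible, there is $\rho\in\Hs(S^\circ)$ whose potential for the interpolating kernel equals $h$ plus a constant on each component. Its potential for the kernel of the circles is then $h-s\mathcal R(\cdot,\rho)$, which is smooth. By \eqref{CP}, a primitive of $\rho$ on each circle is a superposition of the functions $\psi_\xi$. It satisfies the hypotheses of Proposition \ref{gauss}, with each constant controlled by a $C^k$ norm of $h$.

Expanding $\mathcal R$ in a Fourier series, we find that the logarithmic derivative in $s$ of the normalizing constant of \eqref{tilt} is
\[
-\frac12\operatorname{Tr}K(I+sK)^{-1}+\Big[m(u_1)-\frac\beta2\mathcal R(m,m)\Big]+O(n^{-\eps}).
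\]
The bracket is the derivative in $s$ of the maximum \eqref{var} for the interpolating kernel. Integrate over $s\in[0,1]$ and add Proposition \ref{ref} for each circle. Since $T$ multiplies $r_e$ by $|T'(e)|$, we obtain
\begin{equation}\label{fixed}
\log\widehat Z(\nu,W,u)=\mathcal A(S)+\frac1{16}\sum_{\rm endpoints}\log r_a+\frac1\beta\D_S(\varphi^r-\beta U^\sigma)+\frac q2\log\frac\beta2+\sum_aC_a+o(1).
\end{equation}
Here $\varphi^r$ is as in Proposition \ref{fp}. We have used that $\D_S$ ignores locally constant functions.
\medbreak

\emph{Step 3: summation.} To remove the normalization in \eqref{Zhat}, we use
\[
\int\log\nu\,d\nu=n\int\log(nw)\,d\mu+\int_S\log w\,d\sigma-|m|\log(en)+o(1).
\]
Together with the factor $c_\beta^{n-|m|}$, this produces the first line of Theorem \ref{main}, the term $-\vt\int_S\log w\,d\sigma$, and a factor $(en)^\vt/c_\beta$ for each $y_i$.

Extend $\varphi^r$ by $g$ off $S$, and put $J(\rho)=\rho(\varphi^r)-\frac\beta2\En(\rho)$. Up to $o(1)$, the terms that involve $\sigma$ add up to $J(\sigma)+\frac1\beta\D_S(\varphi^r-\beta U^\sigma)$. By \eqref{var}, this is the maximum of $J$ over $\sigma+\Hs(S)$. That affine space contains a unique $\omega_y$ whose potential is constant on each $S_j$. Using $\omega_y$ as the base point instead, we see that the maximum equals
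\[
J(\omega_y)+\frac1\beta\D_S(\varphi^r).
\]
Proposition \ref{fp} evaluates the second term. Since $\log(1/r_a)=p_a^{-1}\log(nb_a)$, its logarithms combine with those of \eqref{fixed} to give $\sum\kappa_a\log(nb_a)$. The constants $C_a$, $q_a^2k_a/\beta$ and $\frac12\log\frac\beta2$ combine to a constant $C$ of the stated form.

The density of $\omega_y$ on $S$ has at most inverse square root singularities and depends smoothly on the $y_i$. At a cost $o(1)$, we may thus remove the truncation in $J(\omega_y)$. We may also move each $y_i$ to its outpost, except in the interaction between particles at the same outpost. Let $r_at_i$ be the arc-length coordinate of $y_i$. For small $\delta$, we have $n\sum V_{\rm eff}(y_i)=\sum t_i^{p_a}+o(1)$. Since $m_a\prec1$, the restriction $|t_i|\lesssim n^\delta$ can be dropped from the resulting integral. Integration over the $y_i$, with the factors $1/m_a!$, therefore yields the term of $\Theta_n(g)$ indexed by $(n_j,m_a)$, times $1+o(1)$.

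It remains to discard the terms of $\Theta_n(g)$ that violate \eqref{sector}. For $m\le\sqrt n$, rescaling the $t_i$ by $m^{1/p_a}$ gives
\[
\log\mathcal M_a(m)\le-cm^2\log n+Cm\log n.
\]
Moreover, $\En(\omega)$ is a fixed quadratic form in the masses of $\omega$, and it is positive definite when all $m_a=0$. If $B$ is the sum of the absolute values of these masses, the corresponding term is thus at most $\exp(-cB^2+CB\log n)$. A term with $B=O(1)$ and all $m_a=0$ shows that $\Theta_n(g)\ge c$. Hence the discarded terms are negligible.

This proves Theorem \ref{main}. Theorem \ref{clt} follows by subtracting the case $g=0$. \qed

\end{document}
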